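\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,tabularx}
\usepackage[skip=5pt,indent=0pt]{parskip}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\dbm}{d_{\mathrm{BM}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}

\title{A Linear Bound for the Banach--Mazur Distance\\ Between Arbitrary Convex Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For any two convex bodies $K,L\subset\R^n$, with no symmetry assumed, we prove
\[
\dbm(K,L)\le(6+4\sqrt2)\,n<12n .
\]
A simplex is at distance at least $n$ from a ball, so the Banach--Mazur diameter of the space of all $n$-dimensional convex bodies has order exactly $n$. This removes the polylogarithmic factor from the bound of Bizeul and Klartag. The position we construct also has nearly maximal volume, and it controls the negative homothety ratio at the same time. The proof rests on conic determinant certificates like those that Zhou used for cuts of the John ellipsoid. We replace their balance condition by an exponential penalty. A single supporting inequality can then be added at bounded cost, with enough weight to reverse the sign of the determinant.
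\end{abstract}

\section{Introduction}\label{sec:intro}

Convex bodies in this paper are compact and have interior points, and they need not be symmetric. For two such bodies $K,L\subset\R^n$, the Banach--Mazur distance is
\begin{equation}\label{eq:def}
\dbm(K,L)=\inf\{r\ge1:\ K'\subseteq L\subseteq z+rK'\},
\end{equation}
where $K'$ ranges over the invertible affine images of $K$ and $z$ ranges over $\R^n$. We study the diameter
\[
D_n=\sup_{K,L\subset\R^n}\dbm(K,L).
\]

For centrally symmetric bodies, the corresponding diameter has order $n$, by theorems of John \cite{John} and Gluskin \cite{Gluskin}. Without symmetry, John's theorem gives only $D_n\le n^2$. A linear bound is known if the outer copy of $K'$ may be reflected \cite{GLMP}. Whether the reflection can be avoided, that is, whether $D_n=O(n)$, is a long-standing problem; see \cite{Rudelson,BK}. We answer it affirmatively.

\subsection{Main results}\label{sec:main}

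Write $\kappa=3+2\sqrt2$.

\paragraph{Linear distance.} The first result determines the order of $D_n$.

\begin{theorem}[linear Banach--Mazur diameter]\label{thm:main}
For every $n\ge1$ and all convex bodies $K,L\subset\R^n$,
\[
\dbm(K,L)\le2\kappa n=(6+4\sqrt2)\,n .
\]
Consequently, $n\le D_n\le(6+4\sqrt2)\,n$.
\end{theorem}

\paragraph{Position and stability.} The position behind this bound retains, up to constant factors, the two basic properties of a position of maximal volume. Let $v(K,L)$ denote the largest volume of an affine image of $K$ contained in $L$.

\begin{theorem}[two-sided John position]\label{thm:position}
Let $K,L\subset\R^n$ be convex bodies, and place the origin at any point of $L$. There are an affine image $K'\subseteq L$ of $K$ and an interior point $c$ of $K'$ such that
\[
L\subseteq2\kappa n\,(K'-c),\qquad
-L\subseteq2n\,(K'-c),\qquad
(\vol K')^{1/n}\ge\tfrac14\,v(K,L)^{1/n}.
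\]
\end{theorem}

The position maximizes an explicit functional. Theorem~\ref{thm:stability} shows that all three estimates persist for near-maximizers, with constants independent of the dimension.

\paragraph{Certificates and computation.} A large containment ratio always exhibits one supporting inequality of $K$ and one point of $L$ that improve the functional by a definite factor. If both bodies start in John position, $O(n\log(n+1))$ such updates reach the ratio $16n$.

\paragraph{Organization.} Section~\ref{sec:prelim} introduces the certificates and proves two estimates for exponential weights. Section~\ref{sec:proof} starts from the simplex, establishes the determinant estimate and proves Theorem~\ref{thm:main}. Section~\ref{sec:stability} treats volume and stability and proves Theorem~\ref{thm:position}. Section~\ref{sec:further} gives further consequences. Table~\ref{tab:results} lists the statements.

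\begin{table}[htbp]
\centering\small
\begin{tabularx}{\linewidth}{@{}lXl@{}}
\toprule
Result & Content & Location\\
\midrule
Diameter & $n\le D_n\le(6+4\sqrt2)n$ in every dimension & Theorem~\ref{thm:main}\\
Position & Both homothety ratios linear, with nearly maximal volume & Theorem~\ref{thm:position}\\
Determinant gain & A large ratio yields an improving rank-one update & Theorem~\ref{thm:gain}\\
Stability & Explicit bounds for near-maximizers & Theorem~\ref{thm:stability}\\
Iteration & A bound on the number of updates & Corollary~\ref{cor:iteration}\\
\bottomrule
\end{tabularx}
\caption{Summary of the results.}\label{tab:results}
\end{table}

\subsection{Related work}\label{sec:related}

John's contact conditions were extended to arbitrary pairs of bodies in \cite{GPT,BR,GLMP}. Gordon, Litvak, Meyer and Pajor \cite{GLMP} deduced that an affine image $K'$ of maximal volume in $L$ satisfies $L\subseteq z-nK'$ for some $z$. This proved a conjecture of Gr\"unbaum \cite{Grunbaum}, and it gives $\dbm(K,L)\le n$ when one body is symmetric. When one body is a simplex, a simplex of maximal volume gives $\dbm(K,L)\le n+2$ \cite{Lassak}.

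For general pairs, Rudelson \cite{Rudelson} proved $D_n\le Cn^{4/3}\log^9(n+1)$. Bizeul and Klartag \cite{BK} obtained
\[
D_n\le Cn\log^{a}(n+1)
\]
with absolute constants $C,a>0$. Their result is the closest predecessor of ours. It uses random rotations and mean-width estimates in isotropic position, and the exponent $a$ improves with those estimates. We know of no earlier bound free of logarithms. A recent survey of the subject is \cite{LS}.

Our method is related to Zhou's determination of the sharp volume contraction of a centrally cut John ellipsoid \cite{Zhou}. That paper works with a conic certificate in place of the unknown ellipsoid. It pairs weighted supporting inequalities with vectors and estimates the determinant of the resulting matrix. A new constraint enters as a rank-one term, and an affine tilt of the old weights restores balance. We also use a certificate, its determinant and a rank-one update. We have $L$ in place of the ball, and we pay for imbalance by a penalty instead of repairing it. No theorem of \cite{Zhou} is needed.

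The other ingredients are classical. Choosing a position by maximizing a determinant goes back to Auerbach's lemma and to Lewis \cite{Lewis}. Our penalty is the logarithmic Laplace transform of $K$, which underlies Klartag's perturbation method \cite{Klartag} and the entropic barrier of Bubeck and Eldan \cite{BE}. Inequality \eqref{eq:maxmean} is a case of a theorem of Fradelizi \cite{Fradelizi}. Lemma~\ref{lem:cost} is the standard comparison of a log-concave tail with an exponential one \cite{BMP}. We prove both. The only substantial result we quote is Pr\'ekopa's theorem \cite{Prekopa}: integrating a log-concave function over some of its variables gives a log-concave function of the others.

\section{Preliminaries}\label{sec:prelim}

Fix convex bodies $K,L\subset\R^n$. The distance is translation invariant, so we assume throughout that $0\in L$.

\subsection{Affine constraints and containment}\label{sec:constraints}

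For an interior point $b$ of $K$, let
\[
\mathcal F_b=\{f:\R^n\to\R\ \text{affine}:\ f\ge0\text{ on }K,\ f(b)=1\}.
\]
Each $f\in\mathcal F_b$ has the form $f(y)=1+\langle\nabla f,y-b\rangle$. The gradients fill the polar body of $b-K$, so $\mathcal F_b$ is compact. By separation, a point lies in $K$ exactly when every $f\in\mathcal F_b$ is nonnegative there. Applying this to $b+w/r$, for $r>0$, gives
\begin{equation}\label{eq:support}
w\in r(K-b)\quad\Longleftrightarrow\quad
\langle\nabla f,w\rangle\ge-r\ \text{ for all }f\in\mathcal F_b .
\end{equation}

\subsection{Exponential weights}\label{sec:weights}

For an affine function $F$, put
\[
Z(F)=\frac1{\vol K}\int_Ke^{F(y)}\,dy,\qquad M(F)=\max_KF .
\]
Let $\mu_F$ be the probability measure on $K$ with density proportional to $e^F$, and let $b_F$ be its barycenter. This point is interior to $K$, and $\int f\,d\mu_F=f(b_F)$ for every affine $f$.

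The first lemma compares the maximum of $F$ with its mean.

\begin{lemma}[maximum and mean]\label{lem:max}
Every affine function $F$ satisfies
\begin{equation}\label{eq:maxmean}
M(F)\le F(b_F)+n .
\end{equation}
If $F\ge0$ on $K$, then also
\begin{equation}\label{eq:Zlower}
Z(F)\ge(1-\theta)^ne^{\theta M(F)}\qquad(0\le\theta<1).
\end{equation}
\end{lemma}

\begin{proof}
Both estimates come from shrinking $K$ toward a point $y_0\in K$ with $F(y_0)=M(F)$. The set $(1-\theta)K+\theta y_0$ lies in $K$. Restricting the integral to this set and changing variables gives
\begin{equation}\label{eq:shrink}
Z(F)\ge(1-\theta)^ne^{\theta M(F)}\,Z\bigl((1-\theta)F\bigr).
\end{equation}
If $F\ge0$ on $K$, the last factor is at least one, which proves \eqref{eq:Zlower}.

For arbitrary $F$, Jensen's inequality gives
\[
\frac{Z((1-\theta)F)}{Z(F)}=\int e^{-\theta F}\,d\mu_F\ge e^{-\theta F(b_F)} .
\]
Together with \eqref{eq:shrink}, this yields $\theta\bigl(M(F)-F(b_F)\bigr)\le-n\log(1-\theta)$. Divide by $\theta$ and let $\theta\downarrow0$.
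\end{proof}

The second lemma bounds the effect of adding one constraint. A function in $\mathcal F_{b_F}$ can take values of order $n$ or more on $K$, but its cost does not depend on $n$.

\begin{lemma}[cost of one constraint]\label{lem:cost}
If $F$ is affine, $f\in\mathcal F_{b_F}$ and $0\le t<1$, then
\begin{equation}\label{eq:cost}
Z(F+tf)\le\frac{Z(F)}{1-t}.
\end{equation}
\end{lemma}

\begin{proof}
We compare the tail $S(u)=\mu_F\{f>u\}$, $u\ge0$, with $e^{-u}$. The function $f$ is positive in the interior of $K$ and has mean one. Hence
\[
S(0)=1,\qquad \int_0^\infty S(u)\,du=1=\int_0^\infty e^{-u}\,du .
\]
The set $\{(y,u):y\in K,\ f(y)>u\}$ is convex, and $e^{F(y)}$ is log-concave. By Pr\'ekopa's theorem, $S$ is log-concave.

Thus $\log S(u)+u$ is concave and vanishes at zero. It equals $-\infty$ for large $u$, because $f$ is bounded on $K$. There is therefore $u_0\in[0,\infty)$ such that $S(u)\ge e^{-u}$ for $u<u_0$ and $S(u)\le e^{-u}$ for $u>u_0$. It follows that
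\[
\int_0^\infty e^{tu}\bigl(S(u)-e^{-u}\bigr)\,du
=\int_0^\infty\bigl(e^{tu}-e^{tu_0}\bigr)\bigl(S(u)-e^{-u}\bigr)\,du\le0 .
\]
Consequently,
\[
\frac{Z(F+tf)}{Z(F)}=\int e^{tf}\,d\mu_F
=1+t\int_0^\infty e^{tu}S(u)\,du
\le1+\frac t{1-t}=\frac1{1-t}.\qedhere
\]
\end{proof}

\subsection{Certificates without balance}\label{sec:certificates}

A \emph{certificate} is a pair $(A,F)$, consisting of an affine map $A:\R^n\to\R^n$ and an affine function $F:\R^n\to\R$, such that
\begin{equation}\label{eq:certificate}
F(y)\ge0\quad\text{and}\quad A(y)\in F(y)L\qquad\text{for all }y\in K .
\end{equation}
We always write $T$ for the linear part of $A$.

Since $L$ is convex, $sL+s'L=(s+s')L$ for $s,s'\ge0$. Sums and positive multiples of certificates are therefore certificates. Since $L$ is compact, so are their limits. There are two basic examples.
\begin{itemize}
\item If $A_0$ is affine and $A_0(K)\subseteq L$, then $(A_0,1)$ is a certificate.
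\item If $f$ is affine and nonnegative on $K$, and $x\in L$, then $(y\mapsto f(y)x,\ f)$ is a certificate. Its linear part $x\,\nabla f^{\mathsf T}$ has rank at most one.
\end{itemize}

To see the connection with \cite{Zhou}, let $L$ be the Euclidean unit ball and let $K$ be given by the inequalities $f_i(y)=\beta_i-\langle g_i,y\rangle\ge0$. The multipliers in that paper satisfy
\[
\|q_i\|\le\alpha_i,\qquad\sum_i\alpha_ig_i=0,\qquad\sum_i\alpha_i\beta_i=n .
\]
They define the certificate $A=\sum_if_iq_i$, $F=\sum_i\alpha_if_i$. The middle equation, called balance, says that $F$ is constant.

We allow $F$ to vary and define the \emph{value} of a certificate by
\begin{equation}\label{eq:value}
\Phi(A,F)=\frac{|\det T|}{Z(F)} .
\end{equation}
A certificate is \emph{normalized} if $\det T\ne0$ and $F(b_F)=n$.

\begin{lemma}[existence and normalization]\label{lem:exist}
The following statements hold.
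\begin{enumerate}
\item[(i)] Every certificate satisfies $A(K)\subseteq M(F)L$.
\item[(ii)] The value $\Phi$ attains a positive maximum $\Phi_*$ on the set of certificates.
\item[(iii)] A certificate with $\det T\ne0$ has a positive multiple that is normalized and has no smaller value. Every maximizer of $\Phi$ is normalized.
\item[(iv)] A normalized certificate satisfies $n\le M(F)\le2n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $0\in L$, we have $F(y)L\subseteq M(F)L$ for $y\in K$. This proves (i).

Taking volumes in (i) and using \eqref{eq:Zlower} with $\theta=1/2$, we obtain
\begin{equation}\label{eq:coercive}
\Phi(A,F)\le\bigl(2M(F)\bigr)^ne^{-M(F)/2}\,\frac{\vol L}{\vol K}.
\end{equation}
The right-hand side tends to zero as $M(F)\to\infty$. An upper bound on $M(F)$ bounds both $A$ and $F$ on $K$. It therefore bounds their coefficients, since $K$ has interior points. The certificates obeying such a bound form a compact set, and $\Phi$ is continuous. Finally, $L$ contains an invertible affine image of $K$, so some certificate has positive value. This proves (ii).

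Suppose that $\det T\ne0$. Then $M(F)>0$ by (i). By \eqref{eq:coercive}, the positive function
\[
\lambda\longmapsto\Phi(\lambda A,\lambda F)=\frac{\lambda^n|\det T|}{Z(\lambda F)}
\]
tends to zero at both ends of $(0,\infty)$, so it attains a maximum. Its logarithmic derivative is $n/\lambda-F(b_{\lambda F})$. At any maximum point, $\lambda F(b_{\lambda F})=n$. This proves (iii).

Statement (iv) follows from $F(b_F)=n$ and \eqref{eq:maxmean}.
\end{proof}

\section{Proof of the linear bound}\label{sec:proof}

The simplex supplies the lower bound and suggests the variation needed for the upper bound. We then carry out that variation for an arbitrary certificate.

\subsection{The simplex model}\label{sec:model}

Let $\Delta$ be a simplex with barycentric coordinates $\lambda_0,\dots,\lambda_n$. For $r>0$, the translates of $r\Delta$ are the sets $\{\lambda_j\ge m_j\text{ for all }j\}$ with $1-\sum_jm_j=r$. Hence the least $r$ for which such a translate contains a convex body $C$ is
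\begin{equation}\label{eq:simplexratio}
1-\sum_{j=0}^n\min_C\lambda_j .
\end{equation}

\textbf{The lower bound.} Suppose that $\Delta\subseteq C$ and that $C$ is symmetric about a point $p$. Then $2p-\Delta\subseteq C$, so $\min_C\lambda_j\le2\lambda_j(p)-1$. The quantity \eqref{eq:simplexratio} is thus at least $1-2+(n+1)=n$. This applies to every simplex in $C$, and so
\begin{equation}\label{eq:lower}
D_n\ge n .
\end{equation}

\textbf{The variation.} Now let $\Delta$ have maximal volume in an arbitrary body $L$. Moving its $j$th vertex to $x\in L$ multiplies the volume by $|\lambda_j(x)|$. Therefore $-1\le\lambda_j\le1$ on $L$, and \eqref{eq:simplexratio} gives the known ratio $n+2$.

The inequality $\lambda_j\le1$ follows already from small moves. It bounds the negative homothety ratio. The inequality $\lambda_j\ge-1$, which bounds the positive ratio, comes from a finite rank-one move that reverses the orientation of $\Delta$.

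For a general body $K$, such a move need not keep the image inside $L$. It does preserve the class of certificates, and Lemma~\ref{lem:cost} bounds its cost.

\subsection{A rank-one update and the determinant estimate}\label{sec:update}

Let $(A,F)$ be a certificate with $\det T\ne0$, and put $b=b_F$. Define its two containment ratios by
\begin{equation}\label{eq:ratios}
r_+=\max_{f\in\mathcal F_b,\ x\in L}\bigl(-\langle\nabla f,T^{-1}x\rangle\bigr),\qquad
r_-=\max_{f\in\mathcal F_b,\ x\in L}\langle\nabla f,T^{-1}x\rangle .
\end{equation}
The maxima exist by compactness. They are positive because $L\ne\{0\}$ and the gradients $\nabla f$ fill a neighborhood of the origin. By \eqref{eq:support},
\begin{equation}\label{eq:inclusions}
L\subseteq r_+\,T(K-b),\qquad -L\subseteq r_-\,T(K-b).
\end{equation}

For $f\in\mathcal F_b$, $x\in L$ and $0<t<1$, consider the \emph{update}
\begin{equation}\label{eq:update}
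A'(y)=A(y)+tf(y)\,x,\qquad F'=F+tf .
\end{equation}
It is a sum of two certificates, and hence a certificate.

\begin{theorem}[determinant gain]\label{thm:gain}
Let $(A,F)$ be a certificate with $\det T\ne0$. If $r_+>1$, some update \eqref{eq:update} satisfies
\begin{equation}\label{eq:gainplus}
\Phi(A',F')\ge\frac{(r_+-1)^2}{4r_+}\,\Phi(A,F).
\end{equation}
If $r_->1$, some update satisfies
\begin{equation}\label{eq:gainminus}
\Phi(A',F')\ge\frac{(r_-+1)^2}{4r_-}\,\Phi(A,F).
\end{equation}
\end{theorem}

\begin{proof}
We compute the effect of a general update and then choose its weight.

\textbf{Step 1: compare the determinant with the penalty.} The linear part of $A'$ is $T+t\,x\,\nabla f^{\mathsf T}$. The matrix determinant lemma gives
\[
\det\bigl(T+t\,x\,\nabla f^{\mathsf T}\bigr)=\bigl(1+t\langle\nabla f,T^{-1}x\rangle\bigr)\det T .
\]
Lemma~\ref{lem:cost} gives $Z(F')\le Z(F)/(1-t)$. Therefore
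\begin{equation}\label{eq:key}
\frac{\Phi(A',F')}{\Phi(A,F)}\ge(1-t)\,\bigl|1+t\langle\nabla f,T^{-1}x\rangle\bigr| .
\end{equation}

\textbf{Step 2: reverse the sign of the determinant.} Suppose that $r_+>1$. Choose $f$ and $x$ with $\langle\nabla f,T^{-1}x\rangle=-r_+$, and take $t=(r_++1)/(2r_+)\in(0,1)$. Then
\[
1-t=\frac{r_+-1}{2r_+},\qquad 1-tr_+=-\frac{r_+-1}2 .
\]
Substitution in \eqref{eq:key} proves \eqref{eq:gainplus}.

\textbf{Step 3: preserve the sign of the determinant.} Suppose that $r_->1$. Choose $f$ and $x$ with $\langle\nabla f,T^{-1}x\rangle=r_-$, and take $t=(r_--1)/(2r_-)\in(0,1)$. Then
\[
1-t=\frac{r_-+1}{2r_-},\qquad 1+tr_-=\frac{r_-+1}2 ,
\]
and \eqref{eq:key} proves \eqref{eq:gainminus}.
\end{proof}

\subsection{Completion of the geometric bound}\label{sec:completion}

It remains to turn a normalized certificate into a position of $K$. Write $M=M(F)$ and $b=b_F$, and set
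\begin{equation}\label{eq:position}
K'=\frac1M\,A(K),\qquad c=\frac1M\,A(b).
\end{equation}
Then $K'$ is an invertible affine image of $K$, the point $c$ is interior to $K'$, and $T(K-b)=M(K'-c)$. By Lemma~\ref{lem:exist}, $K'\subseteq L$ and $M\le2n$. Since $K'-c$ is convex and contains the origin, \eqref{eq:inclusions} gives
\begin{equation}\label{eq:sandwich}
K'\subseteq L,\qquad L\subseteq2n\,r_+(K'-c),\qquad -L\subseteq2n\,r_-(K'-c).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:exist}, there is a certificate of maximal value, and it is normalized. No update increases its value. Theorem~\ref{thm:gain} therefore shows that either $r_+\le1$ or
\[
(r_+-1)^2\le4r_+ .
\]
In both cases $r_+\le3+2\sqrt2=\kappa$. The first two inclusions in \eqref{eq:sandwich} give $\dbm(K,L)\le2\kappa n$. The lower bound on $D_n$ is \eqref{eq:lower}.
\end{proof}

\section{Position and stability}\label{sec:stability}

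The same estimates apply when the certificate is not optimal. Define the \emph{gap} of a normalized certificate by
\[
G=\log\frac{\Phi_*}{\Phi(A,F)}\ge0 .
\]
We first bound the volume of its position and then the two containment ratios.

\subsection{The volume of the certified copy}\label{sec:volume}

\begin{lemma}[volume retained]\label{lem:volume}
For a normalized certificate with gap $G$, the body \eqref{eq:position} satisfies
\[
\vol K'\ge e^{-G}\,4^{-n}\,v(K,L).
\]
\end{lemma}

\begin{proof}
We compare with a balanced certificate. Let $A_0$ be any affine map with $A_0(K)\subseteq L$, and let $T_0$ be its linear part. The certificate $(nA_0,n)$ has value $(n/e)^n|\det T_0|$. Hence
\begin{equation}\label{eq:compare}
|\det T|=e^{-G}\Phi_*Z(F)\ge e^{-G}(n/e)^n\,|\det T_0|\,Z(F).
\end{equation}

Put $u=M/n$, so that $1\le u\le2$. Inequality \eqref{eq:Zlower} with $\theta=1-1/u$ gives $Z(F)\ge u^{-n}e^{n(u-1)}$. Divide \eqref{eq:compare} by $M^n=(nu)^n$ and multiply by $\vol K$ to obtain
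\[
\vol K'\ge e^{-G}\bigl(u^{-2}e^{u-2}\bigr)^n\vol A_0(K).
\]
The function $u^{-2}e^{u-2}$ decreases on $[1,2]$ and equals $1/4$ at $u=2$. Maximizing over $A_0$ finishes the proof.
\end{proof}

\subsection{Stability of the two containments}\label{sec:containments}

\begin{theorem}[dimension-independent stability]\label{thm:stability}
For a normalized certificate with gap $G$, put
\[
\kappa_\pm(G)=\Bigl(e^{G/2}+\sqrt{e^G\pm1}\Bigr)^2 .
\]
Then the position \eqref{eq:position} satisfies $K'\subseteq L$ and
\[
L\subseteq2n\,\kappa_+(G)\,(K'-c),\qquad
-L\subseteq2n\,\kappa_-(G)\,(K'-c),\qquad
\vol K'\ge e^{-G}4^{-n}v(K,L).
\]
\end{theorem}

\begin{proof}
By \eqref{eq:sandwich} and Lemma~\ref{lem:volume}, it suffices to prove $r_\pm\le\kappa_\pm(G)$. Since $\kappa_\pm(G)\ge1$, each inequality needs proof only when the corresponding ratio exceeds one.

No update can multiply the value by more than $e^G$. Taking square roots in Theorem~\ref{thm:gain} gives, respectively,
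\[
\sqrt{r_+}-\frac1{\sqrt{r_+}}\le2e^{G/2},\qquad
\sqrt{r_-}+\frac1{\sqrt{r_-}}\le2e^{G/2}.
\]
Solving these quadratic inequalities yields $\sqrt{r_\pm}\le e^{G/2}+\sqrt{e^G\pm1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:position}]
Apply Theorem~\ref{thm:stability} to a maximizer of $\Phi$. Its gap is zero, and $\kappa_+(0)=(1+\sqrt2)^2=\kappa$ and $\kappa_-(0)=1$.
\end{proof}

\section{Further consequences}\label{sec:further}

\subsection{Symmetric hulls}\label{sec:hulls}

Both containments in Theorem~\ref{thm:position} use the same center. The outer copy of $K'$ therefore has room for a symmetrization of $L$.

\begin{corollary}[containment of the difference body]\label{cor:hull}
The position in Theorem~\ref{thm:position} satisfies
\[
\conv\bigl(L\cup(-L)\bigr)\subseteq(6+4\sqrt2)\,n\,(K'-c),\qquad
L-L\subseteq(8+4\sqrt2)\,n\,(K'-c).
\]
\end{corollary}

\begin{proof}
The set $K'-c$ is convex and contains the origin. Take the convex hull of the two inclusions in Theorem~\ref{thm:position} for the first claim, and their Minkowski sum for the second.
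\end{proof}

Thus a centrally symmetric body can always be placed between $L$ and the outer copy of $K'$ without increasing the bound of Theorem~\ref{thm:main}. Section~\ref{sec:model} shows that this stronger requirement forces a ratio of at least $n$ even when $K=L$ is a simplex.

\subsection{An iteration bound}\label{sec:iteration}

Theorem~\ref{thm:gain} also gives a finite procedure. Let $B_2^n$ be the Euclidean unit ball, and suppose that
\begin{equation}\label{eq:rounding}
B_2^n\subseteq K\subseteq RB_2^n,\qquad B_2^n\subseteq L\subseteq RB_2^n .
\end{equation}
Start from the normalized certificate $A(y)=ny/R$, $F\equiv n$. While $r_+>8$, apply the update from \eqref{eq:gainplus}, and then normalize the result by Lemma~\ref{lem:exist}(iii).

\begin{corollary}[number of updates]\label{cor:iteration}
Under \eqref{eq:rounding}, the procedure stops after at most
\[
\frac{n\log(2eR^2)}{\log(3/2)}
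\]
updates. Its final position satisfies $K'\subseteq L\subseteq16n\,(K'-c)$.
\end{corollary}

\begin{proof}
We compare the gain per step with the range of possible values. The initial value is $(n/(eR))^n$. A maximizer has $M(F)\le2n$ and $Z(F)\ge1$, so Lemma~\ref{lem:exist}(i) gives
\[
\Phi_*\le(2n)^n\,\frac{\vol L}{\vol K}\le(2nR)^n .
\]
The function $(r-1)^2/(4r)$ increases for $r>1$ and equals $49/32$ at $r=8$. Each update therefore multiplies the value by more than $3/2$, and normalization does not decrease it. This bounds the number of updates. At termination $r_+\le8$, and \eqref{eq:sandwich} gives the inclusions.
\end{proof}

John's theorem allows $R=n$ after an affine change of each body, which gives $O(n\log(n+1))$ updates. The count assumes that barycenters and the maxima in \eqref{eq:ratios} are available exactly. It is not a bound on arithmetic complexity.

\section{Conclusion}\label{sec:conclusion}

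The Banach--Mazur diameter of the $n$-dimensional convex bodies lies between $n$ and $(6+4\sqrt2)n$. The upper bound comes from maximizing one penalized determinant. The penalty keeps the embedding within a factor $2n$, and it charges a bounded amount for the rank-one move that reverses orientation.

We do not determine the best constant, and our bound improves on $n^2$ only for $n\ge12$. In particular, the method does not decide whether $D_n=(1+o(1))n$. The center of the homothety is also produced by the optimization. We leave open whether a linear bound holds when that center must be the barycenter of both bodies.

\section*{Use of AI-assisted tools}
The results and the text were produced by a large language model. The proofs have not been formally verified.

\end{document}
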